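\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}

\begin{document}

\title[The Tate conjecture for general Prym varieties]{The Tate conjecture for general Prym varieties and the Hodge conjecture for their lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We fix a prime $p$ and an algebraic closure $k$ of $\F_p$.

We study three families of abelian varieties $P$. Each comes with integers $m$ and $n$.
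\begin{itemize}
\item[(J)] Jacobians of curves of genus $g$. Here $m=1$ and $n=g$.
\item[(P)] Prym varieties of connected double covers of curves of genus $g$ with $2s\ge0$ branch points. Here $m=2$ and $n=g-1+s=\dim P$.
\item[(C)] Prym varieties of connected \'etale $\Z/m$-covers of curves of genus $g$, where $m\ge11$ is prime. Here $n=g-1$ and $\dim P=(m-1)n$.
\end{itemize}
The moduli stack $\M$ of these curves or covers is smooth over $\Z[1/m]$, with irreducible fibres of dimension $d\le3n$ (see \cite{ACV}). We say that $P$ \emph{specialises into} a subset $U$ of $\M$ if the closure of its moduli point meets $U$.

Let $P$ be defined over a finitely generated field. The Tate conjecture says that the classes in $H^{2i}(\overline P,\Q_\ell(i))$ fixed by an open subgroup of the Galois group are spanned by algebraic cycles. Write $G_\ell$ for the identity component of the Zariski closure of the Galois group acting on $V=T_\ell P\otimes\overline\Q_\ell$. In characteristic zero $G_\ell$ lies in the Mumford--Tate group, by a theorem of Deligne, and the Mumford--Tate conjecture says that the two are equal.

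Biswas and Paranjape \cite{BP} proved the Hodge conjecture for a very general complex member of (P), by computing its Mumford--Tate group. In (C) there are Weil classes, which are not generated by divisors. Schoen \cite{Sch} showed that they are algebraic, and the powers of very general abelian covers are treated in \cite{O2}. Results on very general members leave out countably many subvarieties, whose union can be dense. In characteristic $p$ the corresponding statement concerns only the generic point.

Our aim is to show that one closed subset modulo $p$ accounts for all possible exceptions.
\begin{quote}
Suppose that $n\ge41$ and $p\nmid m$. There is a dense Zariski open subset $U$ of $\M\otimes\F_p$ such that the Tate conjecture holds for all powers of \emph{every} $P$ which specialises into $U$. If such a $P$ has characteristic zero, then the Hodge conjecture for all its powers and the Mumford--Tate conjecture hold too.
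\end{quote}
This covers every point of $U$ over every finitely generated field, and every lift of such a point, however ramified. For points which are algebraic over $\F_p$ we quote the Tate conjecture for abelian varieties over finite fields. That follows from Milne's work \cite{Mi1} and the recent proof of the Hodge conjecture for CM abelian varieties \cite{O1}; see \cite{Mi2}. We use \cite{O1} nowhere else. At all remaining points we determine the monodromy. In (C) it never drops. In (J) and (P) it drops only through an isogeny factor of dimension at most three; compare the density theorems of Colombo and Pirola \cite{CP} for such factors. We construct no new cycles, and we do not obtain a Zariski open subset of the complex moduli space.

The statement on monodromy is of Zilber--Pink type. Over $\mathbb C$, atypical loci of positive dimension are controlled by Baldi, Klingler and Ullmo \cite{BKU}. Urbanik and Yang \cite{UY} prove density and non-density results for special loci of curves in large characteristic. Our argument works for every $p\nmid m$, and it also reaches isolated points over number fields. Maulik and Poonen \cite{MP} show that the locus where the Picard number jumps is nowhere dense $p$-adically. In (C) we find that the whole Hodge locus misses every residue disc over $U$. Dwork and Ogus \cite{DO} and Oort and Sekiguchi \cite{OS} showed that the canonical lift of an ordinary Jacobian is in general not a Jacobian. We find the Mumford--Tate groups of all the lifts of a general curve.

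Two ideas are borrowed. The description of local monodromy by Serre--Tate parameters is developed by Chai \cite{Ch} and Jiang \cite{Ji}, and the use of a totally degenerate fibre to study $p$-adic monodromy goes back to Faltings and Chai \cite{FC}. The new step is Lemma~\ref{generic}: at the generic point, any $4n-17$ independent relations among the Serre--Tate parameters cut out an Artinian scheme.

Section 1 contains the linear algebra and the group theory. In section 2 we construct degenerate covers whose monodromy pairings are band matrices. Section 3 uses them to produce $U$, and section 4 proves the theorem. From now on $n\ge41$ and $p\nmid m$. We put
\[ c=4n-17,\qquad\text{so that}\qquad c\ge\tfrac72(n+1)>d. \]

\section{Matrices and monodromy groups}

In this section the scalars are algebraically closed of characteristic zero. In cases (J) and (P) put $H=\Sp(V)$. Let $\fn$ be the space of symmetric $n\times n$ matrices, with its action of $\Lambda=\GL_n$.

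In case (C), $V$ is the sum of eigenspaces $V_\chi$ of dimension $2n$, indexed by the non-trivial characters of $\Z/m$. Choose a set $\Phi$ containing one character from each pair $\{\chi,\chi^{-1}\}$. Put $H=\prod_\Phi\SL(V_\chi)\subset\Sp(V)$. Let $\fn=\bigoplus_\Phi M_n$, with its action of $\Lambda=\prod_\Phi(\GL_n\times\GL_n)$.

For $X\in\fn$ let $\rho(X)$ be the rank of $X$ or, in case (C), the least rank of one of its blocks. Call a subspace $T\subset\fn$ \emph{thin} if
\[ \dim\{X\in T:\rho(X)\le\rho\}\le\tfrac72\rho\qquad\text{for all }\rho\ge0 . \]

\begin{lemma}\label{move}
Let $T$ be thin and let $\fu\subset\fn$ be a subspace of codimension $c$. Then $T\cap\gamma\fu=0$ for all $\gamma$ in a dense open subset of $\Lambda$.
\end{lemma}
\begin{proof}
Let $O$ be one of the finitely many orbits on which $\rho\ge1$. Let $Z$ be a component of $\fu\cap O$, of codimension $\kappa$ in $O$. It suffices to show that $\kappa\ge c\rho/(n+1)$. Indeed, then $\kappa\ge\dim(T\cap O)$, so $T\cap\gamma\fu\cap O$ is finite for general $\gamma$ by Kleiman's theorem \cite{Kl}. Being stable under scalars, it is empty.

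Choose coordinates in which a smooth point $X$ of $Z$ is $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ in every block. Write a general element as $\left(\begin{smallmatrix}a&b\\b'&e\end{smallmatrix}\right)$, with $b'=b^t$ in the symmetric case. Near $X$ the orbit is given by $e=b'a^{-1}b$, and its tangent space by $e=0$. Let $E$ be the space of linear forms which vanish on $\fu$ and depend only on $e$. As $T_XZ\subset\fu$, we have $\dim E\ge c-\kappa$.

For $w\in E$ the quadratic form $w(b'b)$ vanishes on $T_XZ$, so its rank is at most $2\kappa$. Regard $w$ as a matrix, block diagonal in case (C). The quadratic form has rank $\rho\rk w$ in the symmetric case, and at least $2\rho\rk w$ in case (C). Thus the largest rank $r$ in $E$ is at most $2\kappa/\rho$, respectively $\kappa/\rho$.

We now follow Flanders \cite{Fl}. Put an element $w_0\in E$ of rank $r$ in the normal form above. The Schur complements of $w_0+\epsilon w$ vanish for every $w\in E$. So the new blocks of $w$ satisfy $e=0$ and $b'b=0$. The off-diagonal parts are therefore isotropic for the non-degenerate form $\operatorname{tr}(b'b)$, and fill at most half of their space. Hence $\dim E\le r(n-\rho+1)/2$, respectively $\dim E\le r(n-\rho)$. In both cases $c-\kappa\le\kappa(n-\rho+1)/\rho$, as required.
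\end{proof}

Call a subgroup of $\GSp(V)$ \emph{large}, in cases (J) and (P), if it contains $\Sp(V')$ for a symplectic subspace $V'$ of codimension at most $6$. In case (C) call it large if it contains $H$.

Let $\mu$ be a cocharacter with weights $0$ and $1$ on two Lagrangian subspaces of $V$. In case (C) assume that each weight has multiplicity $n$ on each $V_\chi$. The part of weight one of the Lie algebra of $H$ is then $\fn$.

\begin{lemma}\label{group}
Let $G\subset\GSp(V)$ be a connected reductive group containing $\mu$, with Lie algebra $\fg$. In case (C) assume that the $V_\chi$ are $G$-modules, either all irreducible or all reducible. If $\fg\cap\fn$ has codimension at most $c$ in $\fn$, then $G$ is large.
\end{lemma}
\begin{proof}
Suppose that a reductive Lie algebra acts faithfully on a space $E$, and that a cocharacter has weights $0,1$ on $E$. The part of weight one has dimension at most $(\dim E)^2/4$. If $E$ is irreducible, the cocharacter is non-central in at most one simple factor. This factor acts on a tensor factor $E'$ of $E$. By the classification in \cite[1.3]{De}, either $E'$ is the standard representation of $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{so}$, or it is an exterior power or spin representation and the part of weight one has dimension at most $\dim E'$. Consequently:
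\begin{quote}
$(*)$ If $E$ is irreducible of dimension $2j\ge16$, then the derived algebra is $\mathfrak{sl}(E)$, $\mathfrak{sp}(E)$ or $\mathfrak{so}(E)$, or the part of weight one has dimension at most $j^2/4$.
\end{quote}

In cases (J) and (P), write $V$ as an orthogonal sum of symplectic submodules, each irreducible or a sum of two dual isotropic submodules. A symplectic submodule of dimension $2j$ forces $j(n-j)\le c<4(n-4)$, so $j\le3$ or $j\ge n-3$. If all summands had $j\le3$, some partial sum would have $4\le j\le6$. So one summand $V'$ has $j\ge n-3$. If the image of $\fg$ did not contain $\mathfrak{sp}(V')$, its part of weight one would have dimension at most $j^2/4$. The codimension would then exceed $j^2/4>c$. So $\mathfrak{sp}(V')$ is a simple factor of $\fg$. It acts trivially on $V'^\perp$, which has dimension at most $6$.

In case (C), a proper non-zero summand of $V_\chi$ with weight multiplicities $a,b$ imposes $a(n-b)+b(n-a)\ge n$ conditions on the corresponding block. As $|\Phi|\ge5$, the $V_\chi$ are irreducible. By $(*)$ and $n(n-1)/2>c$, a simple factor of $\fg$ maps onto each $\mathfrak{sl}(V_\chi)$. These factors are distinct for distinct $\chi\in\Phi$, since otherwise the codimension would be at least $n^2$.
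\end{proof}

\section{Totally degenerate covers}

Let $\Sigma$ be an oriented triangulated surface. Take a projective line over $k$ for each triangle, with three points corresponding to its sides, and glue these lines along the interior edges. Call the resulting curve $C(\Sigma)$. If $\Sigma$ is closed, the first homology of the dual graph of $C(\Sigma)$ is the group of closed $1$-cochains on $\Sigma$.

Let $\Delta$ be the cylinder with vertex set $\Z$ and triangles $[i,i+1,i+3]$ and $[i,i+2,i+3]$. For a closed cochain, write $x_i$ for its value on $[i,i+1]$. Its value on $[i,i+2]$ differs from $x_i+x_{i+1}$ by a constant independent of $i$. When this constant vanishes, the values on the edges are
\begin{equation}\label{edges}
x_i,\qquad x_i+x_{i+1},\qquad x_i+x_{i+1}+x_{i+2}.
\end{equation}

We now define a nodal curve $C_0$ with an action of $\Z/m$. Let $Y$ be the first homology of its dual graph with coefficients in $\Z[1/m]$ if $m=1$, and the kernel of the norm on this group otherwise. By a \emph{bridge} we mean a line joining two points exchanged by an involution; the involution is extended to the bridge with two fixed points.
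\begin{enumerate}
\item In case (J), take the triangles of $\Delta$ on the vertices $0,\dots,n$, and add $[0,1,2]$ and $[n-2,n-1,n]$. This is a sphere $\Sigma_n$. Put $C_0=C(\Sigma_n)$.
\item In case (P) with $s\ge3$, remove the last triangle from $\Sigma_{g+2}$ and attach $[j-2,j-1,j]$ for $g+2<j\le n$. This is a disc $\Sigma$ with $g$ interior vertices and $s$ boundary edges. Join two copies of $C(\Sigma)$ by a bridge at each boundary edge. Then $Y$ consists of the closed cochains on $\Sigma$.
\item In case (C), and in case (P) with $s=0$, take $C(\Delta/mn\Z)\to C(\Delta/n\Z)$. The $\chi$-part of $Y$ is given by \eqref{edges} with $x_{i+n}=\chi(1)x_i$.
\item In case (P) with $s=1$ or $2$, start from (3) with $n-1$ in place of $n$. Consider the two nodes over the edge $[0,1]$. For $s=1$, insert a line at each of them and join these lines by a bridge. For $s=2$, separate their branches and join conjugate branches by two bridges. Then $Y$ consists of the anti-invariant closed cochains which are allowed two different values $x_0'$, $x_0''$ on the two sides of $[0,1]$.
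\end{enumerate}
In (1) and (2) the constant above vanishes because of the triangle $[0,1,2]$, and $x_0,\dots,x_{n-1}$ are coordinates on $Y$.

In every case the quotient is a stable pointed curve with $d$ nodes, and $\Z/m$ acts freely on the nodes of $C_0$. The universal deformation of $C_0$ with its action therefore has base
\[ R=W(k)[[t_1,\dots,t_d]], \]
where $t_i$ smooths the $i$-th orbit of nodes \cite{ACV}. Each node gives a non-zero linear form $e$ on $Y$, up to sign. Let $a_i=\sum e\otimes e$, the sum being over the $i$-th orbit.

We use Mumford's uniformisation \cite[III.5, III.7, III.8]{FC}. It gives a symmetric bimultiplicative form $Q$ on the integral homology of the dual graph, of the shape
\begin{equation}\label{period}
Q(y,y')=(\text{unit of }R)\cdot\prod t_i^{a_i(y,y')} .
\end{equation}
Over $R[1/t_1\cdots t_d]$, the torsion of the Jacobian is that of the $1$-motive defined by $Q$.

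Let $\Omega$ be an algebraic closure of the fraction field of $R/p$. We obtain a geometric generic point $\eta\in\M(\Omega)$ of $\M\otimes\F_p$. The variety $P_\eta$ is ordinary, with \'etale Tate module $L=Y\otimes\Z_p$. Put $N=(\operatorname{Sym}^2L)^{\Z/m}$, and identify $\operatorname{Hom}(N,\overline\Q_p)$ with $\fn$.

\begin{lemma}\label{thin}
The $a_i$ are linearly independent, and their span $T\subset\fn$ is thin.
\end{lemma}
\begin{proof}
A \emph{band matrix} will mean a symmetric matrix with $X_{ij}=0$ for $|i-j|>2$. The band matrices of rank at most $\rho$ depend on at most $3\rho$ parameters. To see this, use induction on the size. If the first row is zero, delete it. Otherwise let $X_{1j}$ be its first non-zero entry, and take the Schur complement of the principal submatrix on $\{1,j\}$. This is again a band matrix. For $j=1$ we have used three parameters and lowered the rank by one. For $j=2$ or $3$ we have used at most five and lowered the rank by two.

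In (1) the squares of the forms \eqref{edges} are a basis of the band matrices, and in (2) we get part of this basis. This settles these two cases.

In (3) the $a_i$ span the space of dimension $3n$ with basis
\[ x_i\otimes x_{i+j}+x_{i+j}\otimes x_i\qquad(i\in\Z/n,\ j=0,1,2). \]
It projects injectively to each block; fix one block. Given two cyclically consecutive indices, exactly three basis elements straddle the gap between them. Setting their coefficients to zero leaves the band matrices, after a cyclic renumbering. So the cone of elements of rank at most $\rho$ has dimension at most $3\rho+3$. This suffices for $\rho\ge6$.

For $\rho\le5$, choose $\rho$ columns spanning the column space. Each is supported on five cyclically consecutive rows, and all other rows vanish. If the size is at least $40$, two consecutive rows therefore vanish. The matrix is then a renumbered band matrix, and we get the bound $3\rho$.

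In (4) put $y=x_0'-x_0''$. Its kernel is the group $Y$ of (3) in size $n-1$; let $T'$ be the corresponding span. For $s=1$ the form $x_0$ is replaced by $x_0'$, $x_0''$ and $y$. For $s=2$ we omit $y$, so it suffices to treat $s=1$. The forms $a_i$ are independent, and rescaling $y$ degenerates $T$ to $T'\oplus\langle yx_0,y^2\rangle$. By semicontinuity it is enough to show that this space is thin. If the coefficient of $y^2$ is non-zero, completing the square uses two parameters and leaves an element of $T'$ of rank at most $\rho-1$. If it is zero and that of $yx_0$ is not, deleting the rows and columns of $y$ and $x_0$ uses six parameters and leaves an element of $T'$ of rank at most $\rho-2$. In the remaining case we are in $T'$.
\end{proof}

Choose an affine scheme $S$, \'etale over $\M\otimes\Z_p$, through which $\eta$ factors. We take its special fibre $S_0$ to be irreducible and ordinary. Let $\Gamma\subset\Lambda$ be the image of $\pi_1(S_0,\eta)$ acting on $L$.

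We need two theorems on an abelian scheme over a smooth variety over a finite field. The first is \emph{independence of $\ell$} \cite{Pa,D1}. The identity component of the monodromy group of the associated overconvergent $F$-isocrystal is reductive. Together with its representation, it is isomorphic to its $\ell$-adic counterpart once $\overline\Q_p$ and $\overline\Q_\ell$ are identified. This holds for the arithmetic and for the geometric groups. The second is \emph{parabolicity} \cite[Theorem 1.1.1]{D2}. If the slopes are constant, the monodromy group of the convergent isocrystal is the stabiliser of the slope filtration in that of the overconvergent isocrystal.

\begin{lemma}\label{dense}
The image of $\Gamma$ in $\GL(\fn)$ is Zariski dense in the image of $\Lambda$.
\end{lemma}
\begin{proof}
Let $\fg$ be the Lie algebra of the geometric $\ell$-adic monodromy over $S_0$. It is semisimple by Deligne's theorem, so it lies in that of $H$. Let $E$ be $V$ or, in case (C), one of the $V_\chi$. By \eqref{period}, $\fg$ contains the $a_i$, acting on $E$ as nilpotent operators of rank one. Their images are the lines spanned by the forms $e$. These span the toric part $E_0$ of $E$, which is also the common kernel of the $a_i$.

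Decompose $E$ into irreducible $\fg$-modules. An operator of rank one acts on only one summand, so each $e$ lies in a summand. The three forms at a line with three nodes satisfy $e\pm e'\pm e''=0$, and hence lie in the same summand. By connectedness one summand contains all the $e$. The others are killed by every $a_i$, so they lie in $E_0$ and are zero. Thus $E$ is irreducible. By Kostant's theorem \cite[Theorem 1.5]{Ka2}, $\fg$ acts on it through $\mathfrak{sl}(E)$ or $\mathfrak{sp}(E)$.

An isomorphism of $\fg$-modules $V_\chi\to V_{\chi'}$ would send the form of each edge of $\Delta$ to a multiple of the form of the same edge. The triangle relations force all the multiples to be equal. Comparing $x_0$ with $x_n$ then gives $\chi=\chi'$. So no $V_\chi$ is self-dual, and by Goursat's lemma $\fg$ is the Lie algebra of $H$ in all cases.

By the two theorems quoted, the convergent monodromy group contains the parabolic subgroup of $H$ with unipotent radical $\fn$. Its image on the unit root part lies in the Zariski closure of $\Gamma$. A Levi subgroup has the same image in $\GL(\fn)$ as $\Lambda$.
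\end{proof}

\section{Serre--Tate parameters}

Let $x$ be an ordinary geometric point of $\M\otimes\F_p$. Its universal deformation ring $(\OO_x,\fm_x)$ is a power series ring in $d$ variables over the Witt vectors. Let $L_x$ be the \'etale Tate module of $P_x$, and put $N_x=(\operatorname{Sym}^2L_x)^{\Z/m}$. The polarisation has degree prime to $p$, so Serre--Tate theory \cite{Ka1} gives a homomorphism of $\Z_p$-modules
\[ q:\operatorname{Sym}^2L_x\longrightarrow1+\fm_x . \]
It is invariant under $\Z/m$, and so factors through the projection to $N_x$. For $K\subset N_x$, let $I(K)$ be the ideal generated by the $q(w)-1$ with $w\in K$.

We compute $q$ at $\eta$. The Frobenius lift $t_i\mapsto t_i^p$ gives a homomorphism $R\to W(\Omega)$ sending $t_i$ to its Teichm\"uller representative $[t_i]$. Taylor expansion extends it to
\[ \iota:R\to W(\Omega)[[z_1,\dots,z_d]],\qquad t_i\mapsto[t_i]+z_i . \]
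The Kodaira--Spencer map is an isomorphism, so the target is $\OO_\eta$. For $f\in R\smallsetminus pR$ put $\langle f\rangle=\iota(f)/[\bar f]$. Discard the Teichm\"uller factors of the units in \eqref{period} and extend $\Z_p$-linearly. This attaches to $w\in N$ a vector $a(w)\in\Z_p^d$ and a unit $u_w\in1+\fm_R$. The extension class of the $p$-divisible group is the Kummer class of $Q$, and Teichm\"uller representatives are $p$-divisible. Hence, up to an overall sign convention,
\begin{equation}\label{ST}
q(w)=\langle u_w\rangle\prod\langle t_i\rangle^{a_i(w)} .
\end{equation}
The automorphisms of $\Omega$ over the function field of $S_0$ act on $\OO_\eta$, and on $N$ through $\Gamma$. The map $q$ is equivariant.

\begin{lemma}\label{inj}
If $w\in N$ and $q(w)\equiv1\pmod{p\OO_\eta}$, then $w=0$.
\end{lemma}
\begin{proof}
The linear term of \eqref{ST} gives $\sum a_i(w)\,dt_i/t_i+d\bar u_w/\bar u_w=0$. So $p$ divides $a(w)$, and $\bar u_w$ is a $p$-th power. Extracting $p$-th roots and repeating, we get $a(w)=0$.

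The elements $w$ in question form a $\Gamma$-submodule. By Lemma~\ref{dense}, their span over $\overline\Q_p$ is a sum of some of the blocks of $\fn^*$. Since $a$ is non-zero on every block, the span is zero.
\end{proof}

\begin{lemma}\label{generic}
For every direct summand $K\subset N$ of rank $c$, the ring $\OO_\eta/I(K)$ is Artinian.
\end{lemma}
\begin{proof}
We may replace $K$ by a translate under $\Gamma$. By Lemmas~\ref{move}, \ref{thin} and~\ref{dense} we may then assume that $K^\perp\cap T=0$. This says that $a(K)$ has finite index in $\Z_p^d$. Choose $b\ge0$ and $w_1,\dots,w_d\in K$ such that $a(w_i)$ is $p^b$ times the $i$-th basis vector. Put
\[ f_i=t_i^{p^b}u_{w_i},\qquad R'=W(k)[[f_1,\dots,f_d]]\subset R . \]
As $p,f_1,\dots,f_d$ is a system of parameters, $R'$ is a power series ring and $R$ is finite over it. Let $\sigma$ be the Frobenius lift on $R'$ with $\sigma(f_i)=f_i^p$. It gives an injection $\tau:R'\to W(\Omega)$ which commutes with Frobenius and sends $f_i$ to $[\bar f_i]$.

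Suppose that the lemma fails. By normalising a one-dimensional integral quotient, we get a complete discrete valuation ring $D$ with residue field $\Omega$ and a local homomorphism $\psi:\OO_\eta\to D$. It kills $I(K)$ but not $\fm_\eta$. Put $\phi=\psi\iota$. By \eqref{ST}, $\phi(f_i)=[\bar f_i]$.

We claim that $\phi=\tau$ on $R'$, as maps to $D$. The $f_i$ are a $p$-basis of $R'/p$. So modulo $p^j$ the ring $R'$ is generated by the $f_i$ and by $p^j$-th powers. The two maps agree on the $f_i$. They agree modulo $\fm_D$, and so they agree modulo $\fm_D^j$ on $p^j$-th powers. Letting $j$ grow proves the claim.

Assume first that $pD=0$. Then $\phi(R')\subset\Omega$. As $R$ is integral over $R'$ and $D$ is a domain, $\phi(R)\subset\Omega$. Hence $\psi(z_i)=0$ for all $i$, a contradiction.

Assume now that $D$ has characteristic zero. Then $\phi$ is injective on $R'$, and hence on $R$. Since $c>d$, there is a non-zero $w\in K$ with $a(w)=0$. For $u=u_w$ we have $\phi(u)=[\bar u]$. Let $h\in R'[X]$ be monic with $h(u)=0$. Apply the $j$-th power of the Frobenius of $W(\Omega)$ to the equation $(\tau h)([\bar u])=0$. The injectivity of $\phi$ gives
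\[ (\sigma^jh)(u^{p^j})=0\qquad\text{for all }j . \]
The coefficients of $\sigma^jh$ are constants modulo $(t_1,\dots,t_d)^{p^j}$. So a product of $\deg h$ series of the form $u^{p^j}-\lambda$ vanishes to order at least $p^j$ at $t=0$. Here the $\lambda$ are constants algebraic over $W(k)$. If $u$ is not constant, each factor vanishes to order at most that of $u-u(0)$, since $u(0)\neq0$ and the characteristic is zero. This is absurd for large $j$. So $u\in1+pW(k)$ and $q(w)\equiv1\pmod p$, contrary to Lemma~\ref{inj}.
\end{proof}

\begin{lemma}\label{open}
There is a dense open subset $U$ of the ordinary locus of $\M\otimes\F_p$ such that $\OO_x/I(K)$ is Artinian for every $x\in U(k)$ and every direct summand $K\subset N_x$ of rank $c$.
\end{lemma}
\begin{proof}
By Nakayama's lemma, $\fm_x^\nu\subset I(K)$ is equivalent to
\begin{equation}\label{nak}
\fm_x^\nu\subset I(K)+\fm_x^{\nu+1}.
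\end{equation}
As $q(p^\nu N_x)\subset1+\fm_x^{\nu+1}$, this depends only on $K$ modulo $p^\nu$. The direct summands of rank $c$ form a compact space. So by Lemma~\ref{generic} there is one $\nu$ for which \eqref{nak} holds at $\eta$ for all $K$.

It remains to spread out finitely many conditions. Shrink $S$ so that it has \'etale coordinates $y_1,\dots,y_d$. For a perfect ring $B$ over $S_0$ put
\[ \OO_B=W(B)[z_1,\dots,z_d]/(p,z_1,\dots,z_d)^{\nu+1}, \]
and map its spectrum to $S$ by $y_i\mapsto[y_i]+z_i$. If $B$ is the field of a geometric point $x$, this ring is $\OO_x/\fm_x^{\nu+1}$. Once the \'etale part of $P[p^\nu]$ is trivialised over $B$, the map $q$ with values in $\OO_B$ is defined, functorially in $B$: one lifts a point of order $p^\nu$ and multiplies the lift by $p^\nu$.

The functor $B\mapsto\OO_B$ commutes with filtered colimits. So the finitely many identities expressing \eqref{nak} over $\Omega$ hold over the perfection of a finitely generated subalgebra. By Chevalley's theorem, the image of its spectrum contains a dense open subset of $S_0$. Let $U$ be the image of this subset in $\M\otimes\F_p$.
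\end{proof}

\section{The main theorem}

We fix $U$ as in Lemma~\ref{open}. We shall use the theorems of Tate, Zarhin, Mori and Faltings on an abelian variety over a finitely generated field. They say that $G_\ell$ is reductive, that its commutant is spanned by the geometric endomorphisms, and that Tate classes of degree two are spanned by divisors.

\begin{lemma}\label{large}
Let $P$ be defined over a finitely generated field and specialise into $U$. Assume that its moduli point is not algebraic over $\F_p$. Then $G_\ell$ is large for every $\ell$ different from the characteristic.
\end{lemma}

The proof uses the next two lemmas, which we give first.

\begin{lemma}\label{small}
Let $B$ be an abelian variety of dimension at most three over a finitely generated field. In characteristic zero, $B$ satisfies the Mumford--Tate conjecture, and the Hodge classes on its powers are generated by divisors. In characteristic $p$, if $B$ is ordinary, the Tate classes on its powers are generated by divisors.
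\end{lemma}
\begin{proof}
For the Hodge classes see \cite{MZ}. The Mumford--Tate conjecture over number fields is in \cite{Lo}. It extends to finitely generated fields by choosing a specialisation with the same Mumford--Tate group \cite[5.2]{An}.

In characteristic $p$, spread $B$ out to a family with ordinary fibres. By Serre's theorem on Frobenius tori (see \cite{D1}), the Frobenius torus of some closed fibre is a maximal torus of $G_\ell$. By Zarhin \cite{Za}, an ordinary abelian variety of dimension at most three over a large enough finite field $\F$ is neat. That is, its distinct Frobenius eigenvalues are $\alpha_i$ and $|\F|/\alpha_i$, where the $\alpha_i$ and $|\F|$ are multiplicatively independent. Hence $G_\ell$ contains the scalars, and the Lie algebra $\fg$ of $G_\ell\cap\Sp$ has weights $\pm\epsilon_i$ on the Tate module, with the $\epsilon_i$ independent.

All these weights are vertices of their convex hull. So the weights of an irreducible constituent $E$ form one Weyl orbit and have multiplicity one. Non-isomorphic constituents have no weight in common, and every root is a difference of two weights of one constituent. Thus $\fg$ is the product of its images on the constituents, taken up to isomorphism and duality. Each image is irreducible and of maximal rank in $\mathfrak{gl}(E)$, $\mathfrak{sp}(E)$ or $\mathfrak{so}(E)$. By the theorem of Borel and de Siebenthal it is the whole algebra. An orthogonal constituent would have dimension at least four and even multiplicity, which is impossible in dimension six. The tensor invariants of general linear and symplectic groups are generated in degree two.
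\end{proof}

\begin{lemma}\label{cycles}
If $G_\ell$ is large, then the $\ell$-adic Tate conjecture holds for all powers of $P$. In characteristic zero, the Hodge conjecture for all powers and the Mumford--Tate conjecture at $\ell$ hold as well.
\end{lemma}
\begin{proof}
Consider cases (J) and (P). The subspace $V'$ lies in an irreducible constituent of $V$, which is the only one of dimension greater than six. This constituent is symplectic, and $G_\ell$ contains transvections on it. By Kostant's theorem we may enlarge $V'$ to be this constituent. The projector onto $V'$ is the only primitive central idempotent of rank greater than six in $\operatorname{End}(\overline P)\otimes\overline\Q_\ell$, so it is rational. Thus $\overline P$ is isogenous to $P'\times B$, where $\dim B\le3$ and $G_\ell\supset\Sp(V')\times1$. In characteristic $p$ the factor $B$ is ordinary, since $P$ specialises into $U$.

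The invariants of $\Sp(V')$ in the cohomology of a power of $P'$ are generated by divisors. So a Tate or Hodge class on a power of $P$ is a sum of products of divisors with Tate or Hodge classes on a power of $B$. Lemma~\ref{small} shows that it is algebraic. The same lemma shows that $G_\ell$ and the Mumford--Tate group have the same quotient by $\Sp(V')$, so they are equal.

In case (C), Schoen \cite{Sch} proved that for every complex \'etale cyclic cover the lines $\bigwedge^{2n}H^1(P)_\chi$ lie in the span of algebraic classes. The same holds in characteristic $p$, by lifting the cover and specialising the cycles. By the invariant theory of $\SL_{2n}$, the $H$-invariants on a power $P^j$ are generated by contractions and determinants. The contractions are spanned by divisors. The determinants are spanned by the pull-backs of Schoen's lines along the homomorphisms $P^j\to P$. Hence all $H$-invariants are algebraic. In characteristic zero it follows that the Mumford--Tate group lies in $\Gm\cdot H$. Since $G_\ell$ contains $H$ and has non-trivial multiplier, both groups equal $\Gm\cdot H$.
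\end{proof}

\begin{proof}[Proof of Lemma~\ref{large}]
In an \'etale chart of $\M$, the closure of the moduli point has positive dimension and contains a point $x\in U(k)$. Choose in it a one-dimensional integral subscheme through $x$, of the same generic characteristic. The group $G_\ell$ can only shrink under specialisation, so we may replace $P$ by the generic fibre over this subscheme. Now $P$ is defined over a global field. A place over $x$ gives a local homomorphism $\psi:\OO_x\to D$ with $\psi(\fm_x)\ne0$, where $D$ is a complete discrete valuation ring with residue field $k$.

Let $K$ be the set of $w\in N_x$ for which $\psi q(w)$ is a root of unity. It is a direct summand. The group $\psi q(K)$ is finite cyclic, so $\psi q$ is trivial on a direct summand of $K$ of corank at most one. Lemma~\ref{open} therefore gives
\[ \rk K\le c . \]

Next we compute the local $p$-adic monodromy. In characteristic zero we work with $p$-adic representations of the Galois group of the fraction field of $D$, and $G_p$ is the group already defined. In characteristic $p$ we work with $F$-isocrystals over $D$, and $G_p$ denotes the identity component of the arithmetic overconvergent monodromy group on the normalised curve. In both cases the local category is Tannakian over $\Q_p$. The object attached to $P$ is an extension of $L_x\otimes\mathbf 1$ by $L_x^*\otimes\mathbf 1(1)$. So its Tannaka group is $\Gm\ltimes\fu$ with $\fu\subset\operatorname{Hom}(L_x\otimes L_x,\Q_p)$, and restriction embeds it in $G_p$.

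An element $w$ annihilates $\fu$ exactly when the extension of $\mathbf 1$ by $\mathbf 1(1)$ with parameter $\psi q(w)$ splits. This happens exactly when $\psi q(w)$ is a root of unity. In characteristic zero this is Kummer theory, and in characteristic $p$ it is the full faithfulness of the Dieudonn\'e functor \cite{BM}. Thus $\fu=K^\perp$ has codimension at most $c$ in $\fn$, and the factor $\Gm$ supplies the cocharacter $\mu$ of Lemma~\ref{group}.

In case (C) the commutant of $G_\ell$ on $V_\chi$ is obtained by extension of scalars from the $\Q(\zeta_m)$-linear endomorphisms of $\overline P$. Its dimension does not depend on $\chi$. So if one constituent of $V$ has dimension $2n$, then all do. In characteristic $p$ this property passes to $G_p$ by independence of $\ell$.

Lemma~\ref{group} now shows that $G_p$ is large. In characteristic $p$ we conclude by independence of $\ell$. Over a number field, Lemma~\ref{cycles} gives the Mumford--Tate conjecture at $p$. It then holds at every $\ell$ by Larsen and Pink \cite[Theorem 4.3]{LP}, so every $G_\ell$ is large.
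\end{proof}

\begin{thm}
Let $\M$ be one of the families {\rm(J)}, {\rm(P)}, {\rm(C)} with $n\ge41$, and let $p\nmid m$. There is a dense open subset $U\subset\M\otimes\F_p$ such that the following hold for every $P$ over a finitely generated field which specialises into $U$.
\begin{enumerate}
\item All powers of $P$ satisfy the Tate conjecture, for every $\ell$ different from the characteristic.
\item In characteristic zero, for every complex embedding of the field, all powers of $P$ satisfy the Hodge conjecture and $P$ satisfies the Mumford--Tate conjecture.
\item Suppose that the moduli point is not algebraic over $\F_p$. In cases {\rm(J)} and {\rm(P)}, $\overline P$ is isogenous to $P'\times B$, where $\dim B\le3$ and $P'$ has full symplectic monodromy. In case {\rm(C)}, the derived group of $G_\ell$ is $\prod_\Phi\SL(V_\chi)$.
\end{enumerate}
\end{thm}
\begin{proof}
If the moduli point is algebraic over $\F_p$, only (1) is at issue. Then $P$ descends, after a finite extension, to a finite field, and we apply \cite{O1} and \cite{Mi1}; see \cite[Theorem 3.1]{Mi2}. Otherwise $G_\ell$ is large by Lemma~\ref{large}. Lemma~\ref{cycles} gives (1) and (2), and its proof gives (3).
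\end{proof}

\end{document}
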